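\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\jD}{\langle D\rangle}

\begin{document}

\title[Scattering for the defocusing Klein--Gordon equation]{Energy flux, interaction Morawetz estimates and scattering down to the scaling regularity for the defocusing Klein--Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $\partial_{tt}u-\Delta u+u=-u^{3}$ on $\R^3$. We show that all data in $H^s\times H^{s-1}$, $s>\frac12$, give rise to global solutions that scatter. No symmetry is assumed, and the space-time norm of the solution is bounded by a power of the size of the data. The same holds on $\R^2$ for every odd power $p\ge5$ and every $s>1-\frac{2}{p-1}$. An interaction Morawetz inequality for the averaged stress-energy tensor gives a polynomial bound on the whole time axis. The flux of the mollified energy through light cones makes the low frequencies a small potential for the high ones. Together these two facts give an almost conservation law that does not deteriorate with time.
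\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real-valued solutions of
\begin{equation}\label{KG}
\partial_{tt}u-\Delta u+u=-u^p,\qquad u(0)=u_0,\quad \partial_tu(0)=u_1
\end{equation}
on $\R\times\R^d$, where
\begin{equation}\label{range}
(d,p)=(3,3)\qquad\text{or}\qquad d=2,\quad p\ge5\ \text{ odd}.
\end{equation}
These are all the odd powers in dimensions $d\ge2$ that are mass-supercritical and energy-subcritical. We write $\HH^s:=H^s\times H^{s-1}$, $\vec u:=(u,\partial_tu)$ and $\jD:=(1-\Delta)^{1/2}$, and we let $S(t)$ be the free Klein--Gordon group on $\HH^s$. The scaling exponent of the massless equation is
\[
s_c:=\frac d2-\frac2{p-1}\in\Big[\frac12,1\Big).
\]
It is the threshold of the local theory \cite{LS}, and it equals $\frac12$ for the cubic equation on $\R^3$. Set
\[
q_0:=\frac{2(d+2)}d,\qquad q:=\frac{2(d+1)}{d-1},\qquad r:=\frac{d+1}2,\qquad q_c:=(p-1)r .
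\]
Then $q_0<q\le q_c$ and $\frac1r+\frac2q=1$. By a \emph{strong solution} we mean a function $u$ with $\vec u\in C_t\HH^{1/2}$ that satisfies the Duhamel formula and lies in $L^q_{t,x}\cap L^{q_c}_{t,x}$ on compact time intervals. It \emph{scatters} in $\HH^s$ if $S(-t)\vec u(t)$ converges in $\HH^s$ as $t\to\pm\infty$.

For $s=1$ the energy is conserved and solutions are global. They also scatter, by work of Morawetz and Strauss \cite{MS}, Brenner \cite{Br} and Ginibre and Velo \cite{GV} for $d=3$, and of Nakanishi \cite{Na} for $d=2$. These proofs use Morawetz estimates with a fixed center. Such estimates gain only a logarithm, so the resulting space-time bounds are at best exponential in the energy.

For $s<1$ the energy may be infinite. For the massless cubic equation on $\R^3$, Kenig, Ponce and Vega \cite{KPV} obtained global existence for $s>\frac34$. Roy \cite{R1} reached $s>\frac{13}{18}$ by combining the $I$-method of \cite{CKSTT1} with a linear-nonlinear decomposition adapted to subintervals. His bound on the solution grows like a power of the time. Dodson \cite{D1,D2} settled the radial massless problem.

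With a mass term, scattering below the energy norm was obtained on $\R^3$ for $3<p<5$. Roy \cite{R2} treated radial data with $s$ near $1$. Kwon and Roy \cite{KR} removed the symmetry, but their exponent $s<1$ depends on the size of the data. The obstruction is the exponential bound just mentioned: an almost conservation law gains only a power of the frequency cutoff.

For the Schr\"odinger equation the interaction Morawetz estimate \cite{CKSTT2} removes this obstruction. Su and Zhao \cite{SZ} recently proved scattering for the cubic equation on $\R^3$ for all $s>\frac12$; see \cite{NLS2} for $\R^2$. Our main result is the relativistic counterpart.

\begin{thm}\label{main}
Assume \eqref{range} and let $s_c<s\le1$. For every $(u_0,u_1)\in\HH^s$ the problem \eqref{KG} has a unique global strong solution. It belongs to $C(\R;\HH^s)$, depends continuously on the data, and scatters in $\HH^s$. Moreover
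\begin{equation}\label{mainbound}
\sup_{t\in\R}\|\vec u(t)\|_{\HH^s}+\|u\|_{L^{q_c}(\R\times\R^d)}\le C\big(1+\|(u_0,u_1)\|_{\HH^s}\big)^{C},
\end{equation}
where $C$ depends only on $d$, $p$ and $s$.
\end{thm}

As far as we know, the polynomial bound is new even for $s=1$.

We now fix some notation. Implicit constants, and the constants $C$ and $c>0$, depend only on $d,p,s$. A norm $L^a(J)$ is taken over $J\times\R^d$, and $J=[0,T]$ if it is omitted. We write $\partial=(\partial_t,\nabla)$ and $\Box=\partial_{tt}-\Delta$. Let $P_{\le m}$ have symbol $\phi(\xi/m)$, where $\phi$ is smooth, radial, equal to $1$ for $|\xi|\le1$ and supported in $|\xi|\le2$. Let $P_{>m}:=1-P_{\le m}$ and $P_m:=P_{\le m}-P_{\le m/2}$. Frequency parameters are dyadic. Given $N\gg1$ we put
\[
I:=P_{\le N},\qquad U:=Iu,\qquad \RR:=U^p-I(u^p),
\]
so that $\Box U+U+U^p=\RR$.

We shall use the following standard estimates \cite{St,CK}.

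\begin{prop}[\textbf{``Strichartz estimates''}]\label{Str}
If $\Box y+y=F$ on an interval $J\ni t_0$ and $a\in[q_0,q]$, then
\[
\|y\|_{L^a(J)}+\|\jD^{-1}\partial_ty\|_{L^a(J)}+\sup_{J}\|\vec y\|_{\HH^{1/2}}\lesssim\|\vec y(t_0)\|_{\HH^{1/2}}+\|F\|_{L^{q'}(J)} .
\]
\end{prop}

They pair with H\"older's inequality in the form
\begin{equation}\label{Holder}
\|u^{p-1}f\|_{L^{q'}}\le\|u\|_{L^{q_c}}^{p-1}\|f\|_{L^q}.
\end{equation}
We also use the Christ--Kiselev lemma \cite{CK}. It says that an integral operator in time that is bounded from $L^a_t(B_1)$ to $L^b_t(B_2)$, with $a<b$ and $B_1,B_2$ Banach spaces, remains bounded when the integration is restricted to $t'<t$.

The mollified energy will be measured on cones as well as on time slices. Given $T$, let $\Gamma$ consist of the constants in $[0,T]$ and the functions
\[
\gamma(x)=\min\big(T,\max(0,\,t_0\pm|x-x_0|)\big),\qquad (t_0,x_0)\in\R\times\R^d .
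\]
For $\gamma\in\Gamma$ write $f_\gamma(x):=f(\gamma(x),x)$ and define
\[
E_\gamma(U):=\int_{\R^d}\Big(\frac{|\nabla U_\gamma|^2+(1-|\nabla\gamma|^2)(\partial_tU)_\gamma^2+U_\gamma^2}2+\frac{U_\gamma^{p+1}}{p+1}\Big)dx .
\]
For constant $\gamma$ this is the energy of $U$ at time $\gamma$. The divergence theorem gives
\begin{equation}\label{flux}
E_\gamma(U)=E_0(U)+\iint_{0<t<\gamma(x)}\partial_tU\;\RR\,dx\,dt .
\end{equation}
Finally, let $\|f\|_{\MM}$ be the supremum, over the nonconstant $\gamma\in\Gamma$, of $\int_{0<\gamma<T}|f_\gamma|\,dx$. This is the largest integral of $|f|$ over a forward or backward light cone. It is invariant under spatial translations.

Here are the ideas of the proof and the plan of the paper. Section \ref{S:main} reduces Theorem \ref{main} to five propositions.

The stress-energy tensor of \eqref{KG} is not positive semidefinite, so the interaction functional of \cite{CKSTT2} has no evident sign. After averaging over a space-time scale $R$, the tensor is positive up to an error of relative size $R^{-2}$. In Section \ref{S:Mor} this gives a space-time bound that grows like $|J|^{2/3}$ on an interval $J$. The use of positivity is in the spirit of Serre \cite{Se}. Sublinear growth is enough for the classical argument of \cite{MS,GV}, which in Section \ref{S:poly} yields a bound $N^C$ that is uniform in time.

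This bound is far too large to be multiplied by a local energy increment, as in \cite{R1}. Instead we show in Section \ref{S:weight} that a potential is perturbative for high frequencies, for all time, once its integrals over light cones are small compared with the frequency. This is a Stein--Tomas type interpolation argument; related weighted estimates are in \cite{RV,CIW}. The energy flux provides exactly these integrals.

Section \ref{S:high} then obtains a recurrence between frequencies, whose iteration gains more than any power of $N$ and so absorbs the factor $N^C$. We borrow this device from \cite{SZ}; it goes back to the long-time Strichartz estimates of Dodson (see \cite{D1}). Section \ref{S:AC} proves the almost conservation law.

\begin{rem}
We do not reach the endpoint $s=s_c$, because the proof needs a power of $N$ to spare. We also do not treat non-integer powers, because Sections \ref{S:high} and \ref{S:AC} use that a power of a band-limited function is band-limited.
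\end{rem}

\section{Proof of global well-posedness and scattering in $\HH^s$, $s>s_c$}\label{S:main}

Let $u$ be a solution with data in $C_c^\infty$ and $\|(u_0,u_1)\|_{\HH^s}\le A$, where $A\ge1$. Such a solution is global and smooth, because the equation is energy-subcritical. Put $\sigma:=s-s_c$. Let $N$ be the least dyadic number that exceeds a large constant $N_0(d,p,s)$ and satisfies $A^{p+1}\le N^{\sigma/2}$. Define
\begin{equation}\label{param}
E:=N^{2-2s+\sigma},\qquad \lambda:=E^{\frac1{2-2s_c}},\qquad \beta:=N^{-\sigma/8}.
\end{equation}
Thus $\lambda=E$ if $d=3$ and $\lambda=E^{(p-1)/4}$ if $d=2$. In both cases
\begin{equation}\label{lam}
1\le E\le\lambda\le N^{1-\sigma},\qquad A^2N^{2-2s}\le N^{-\sigma/2}E .
\end{equation}
We also fix a dyadic constant $K\ge100p$.

The propositions below are proved under the following hypotheses on $[0,T]$:
\begin{gather}
\sup_{\gamma\in\Gamma}E_\gamma(U)\le E,\label{B1}\\
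\|P_{>N}u\|_{L^{q_c}}\le N^{-\sigma/2},\qquad \|P_{>N}u\|_{L^q}+\sup_{[0,T]}\|P_{>N}\vec u\|_{\HH^{1/2}}\le1,\label{B2}\\
\|P_{\le1}(U\RR)\|_{L^1}+\|P_{\le1}(\partial U\,\RR)\|_{L^1}\le E.\label{B3}
\end{gather}
No constant depends on $T$. By Bernstein's inequality these hypotheses imply
\begin{equation}\label{crude}
\sup_{[0,T]}\|\vec u\|_{\HH^{1/2}}\lesssim E^{1/2},\qquad \|U\|_{L^\infty}+\|\partial U\|_{L^\infty}\lesssim N^{d/2}E^{1/2}.
\end{equation}

\begin{prop}[\textbf{``Interaction Morawetz Estimate''}]\label{Mor}
Assume \eqref{B1}--\eqref{B3} and let $Q:=q_c+p+d+4$. For every interval $J\subset[0,T]$,
\[
\|U\|_{L^Q(J)}^Q\le N^C(1+|J|)^{2/3}.
\]
\end{prop}

\begin{prop}[\textbf{``Polynomial Boundedness''}]\label{Poly}
Assume \eqref{B1}--\eqref{B3}. Then
\[
\|u\|_{L^{q_c}}+\|u\|_{L^q}+\|U\|_{L^{q_0}}+\|\partial U\|_{L^{q_0}}\le N^C .
\]
\end{prop}

Call a function $V\ge0$ on $[0,T]\times\R^d$ \emph{admissible} if
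\begin{equation}\label{adm}
\|V^r\|_\MM\le\lambda,\qquad \|V\|_\MM\le\lambda,\qquad \|V\|_{L^1(J)}\le N^{C_1}(1+|J|)^{d-2}\ \text{ for all }J .
\end{equation}
The constant $C_1=C_1(d,p,s)$ is fixed in Lemma \ref{Lem}. Averages of spatial translates of admissible weights are admissible. Define
\begin{align*}
|f|_X&:=\|f\|_{L^q}+\sup_{[0,T]}\|f\|_{H^{1/2}}+\beta^{-1/2}\sup_{V\text{ admissible}}\|V^{1/2}f\|_{L^2},\\
\|f\|_X&:=|f|_X+|\jD^{-1}\partial_tf|_X .
\end{align*}
These norms are invariant under spatial translations. Hence convolution in $x$ with an integrable kernel is bounded on them.

\begin{prop}[\textbf{``Weighted Strichartz Estimates''}]\label{W}
Let $\mu\ge N^{1-\sigma/2}$, let $V$ be admissible, and let $\Box y+y=F_1+V^{1/2}F_2$ on $[0,T]$. Then
\[
\|P_{>\mu}y\|_X\lesssim\|P_{>\mu}\vec y(0)\|_{\HH^{1/2}}+\|F_1\|_{L^{q'}}+\beta^{1/2}\|F_2\|_{L^2}.
\]
\end{prop}

For $\mu\ge1$ set
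\[
\delta(\mu):=\|P_{>\mu}(u_0,u_1)\|_{\HH^{1/2}},\qquad \delta^*(\mu):=\mu^{-1}+\sum_{1\le K^j\le\mu}K^{-j}\delta(\mu/K^j).
\]
Since $\frac12<s\le1$, Young's inequality gives
\begin{equation}\label{env}
\sum_{\mu\ge1}\mu^{2s-1}\delta^*(\mu)^2\lesssim A^2 .
\end{equation}
It also shows that the tails of this series tend to zero uniformly on compact sets of data in $\HH^s$.

\begin{prop}[\textbf{``Global Control of the High Frequencies''}]\label{High}
Assume \eqref{B1}--\eqref{B3}. Then
\begin{align}
\|P_{>\mu}u\|_X&\lesssim\delta^*(\mu)\lesssim A\mu^{\frac12-s},&&\mu\ge N/K^2,\label{high1}\\
\|P_{>\mu}u\|_{L^{q_c}}&\lesssim A\mu^{-\sigma},&&\mu\ge N/K.\label{high2}
\end{align}
\end{prop}

\begin{prop}[\textbf{``Almost Conservation Law''}]\label{AC}
Assume \eqref{B1}--\eqref{B3}. Then
\[
\sup_{\gamma\in\Gamma}|E_\gamma(U)-E_0(U)|+\|P_{\le1}(U\RR)\|_{L^1}+\|P_{\le1}(\partial U\,\RR)\|_{L^1}\lesssim N^{-\sigma/4}E .
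\]
\end{prop}

We deduce Theorem \ref{main} in three steps.

\begin{enumerate}
\item \textbf{The initial energy.} Sobolev embedding and interpolation give
\[
\|f\|_{L^{p+1}}^{p+1}\lesssim\|f\|_{H^{s_c}}^{p-1}\|f\|_{H^1}^2 .
\]
Therefore $E_0(U)\lesssim A^{p+1}N^{2-2s}\le N^{-\sigma/2}E$. Also $\delta(N)\lesssim AN^{\frac12-s}\le N^{-7\sigma/8}$. So \eqref{B1}--\eqref{B3} hold with strict inequalities when $T=0$.

\item \textbf{Boundedness of the mollified energy.} The left-hand sides of \eqref{B1}--\eqref{B3} are continuous in $T$; for \eqref{B1} this follows from \eqref{flux}. If the three hypotheses hold on $[0,T]$, then Propositions \ref{High} and \ref{AC} improve each of them by a factor $O(N^{-c})$. Hence they hold for every $T$.

Since $N\lesssim A^C$, Proposition \ref{Poly}, \eqref{high1} and \eqref{env} now give \eqref{mainbound} for $t\ge0$. They also give
\begin{equation}\label{tail}
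\|u\|_{L^q([0,\infty))}\lesssim A^C,\qquad \sup_{t\ge0}\|P_{>\mu}\vec u(t)\|_{\HH^{1/2}}\lesssim\delta^*(\mu)\quad(\mu\ge N).
\end{equation}
Negative times follow by time reversal.

\item \textbf{Conclusion.} Let $u,\tilde u$ be two strong solutions on an interval $J\ni0$. Split $J$ into subintervals on which their $L^{q_c}$ norms are small. Proposition \ref{Str} and \eqref{Holder} then give
\begin{equation}\label{diff}
\|u-\tilde u\|_{L^q(J)}+\sup_J\|\vec u-\vec{\tilde u}\|_{\HH^{1/2}}\le C'\|\vec u(0)-\vec{\tilde u}(0)\|_{\HH^{1/2}},
\end{equation}
where $C'$ depends only on the two $L^{q_c}(J)$ norms. This proves uniqueness.

Now approximate data in $\HH^s$ by data in $C_c^\infty$. By \eqref{mainbound} and \eqref{diff} the solutions $u_n$ converge in $L^q(\R\times\R^d)\cap C_t\HH^{1/2}$, and $u_n^p$ converges weakly in $L^{q'}$. The limit is a global strong solution that satisfies \eqref{mainbound} and \eqref{tail}. Since $u^p\in L^{q'}(\R\times\R^d)$, it scatters in $\HH^{1/2}$.

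Finally, by \eqref{tail} and \eqref{env}, the $\HH^s$ norm of $P_{>\mu}\vec u(t)$ tends to zero as $\mu\to\infty$, uniformly in $t$ and uniformly on compact sets of data. So continuity in time, continuous dependence and scattering all pass from $\HH^{1/2}$ to $\HH^s$.
\end{enumerate}

\section{Proof of ``Interaction Morawetz Estimate''}\label{S:Mor}

Let $J=[t_1,t_2]$ and $R:=(1+|J|)^{1/3}$. By \eqref{B1} and \eqref{crude}, $\int|U(t)|^Qdx\le N^C$. So we may assume that $|J|\ge10R$, and it is enough to estimate $U$ on $J'':=[t_1+2R,t_2-2R]$. Let $J':=[t_1+R,t_2-R]$.

\medskip\noindent\textbf{First step: the averaged tensor.} Define
\begin{gather*}
e:=\frac{U_t^2+|\nabla U|^2+U^2}2+\frac{U^{p+1}}{p+1},\qquad j:=-U_t\nabla U,\\
\LL:=U_t^2-e,\qquad T_{ik}:=\partial_iU\partial_kU+\delta_{ik}\LL .
\end{gather*}
The equation for $U$ gives
\begin{equation}\label{cons}
\partial_te+\operatorname{div}j=U_t\RR,\qquad \partial_tj_i+\partial_kT_{ik}=-\partial_iU\,\RR,
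\end{equation}
and
\begin{equation}\label{lag}
\LL=c_pU^{p+1}+\tfrac14\Box(U^2)-\tfrac12U\RR,\qquad c_p:=\tfrac12-\tfrac1{p+1}>0 .
\end{equation}

Choose $\varphi_0\in C_c^\infty(\R)$ supported in $[-1,1]$ and positive in $(-1,1)$. Choose a Schwartz function $\varphi_1\ge0$ on $\R^d$ with Fourier support in the unit ball. Normalize both to have integral one. A bar will denote space-time convolution with $R^{-d-1}\varphi_0(t/R)\varphi_1(x/R)$, evaluated at times in $J'$. Note that $\bar f=\overline{P_{\le1}f}$. By \eqref{lag}, \eqref{B1} and \eqref{B3},
\begin{equation}\label{err}
\bar\LL=w+\epsilon,\qquad w:=c_p\overline{U^{p+1}},\qquad \|\epsilon\|_{L^1(J')}\lesssim E\,(|J|R^{-2}+1).
\end{equation}
Also $0\le w\lesssim\bar e$, and
\begin{equation}\label{pot}
\sup_x\int\frac{\bar e(t,y)}{|x-y|}\,dy\lesssim\frac ER .
\end{equation}

\medskip\noindent\textbf{Second step: the interaction functional.} Let $n:=(x-y)/|x-y|$, let $\Pi$ be the orthogonal projection onto $n^\perp$, and set
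\[
M(t):=\iint\bar j(t,x)\cdot n\ \bar e(t,y)\,dx\,dy .
\]
Then $|M|\lesssim E^2$. By \eqref{cons},
\begin{equation}\label{Mprime}
M'(t)=\iint\frac{\Pi_{ik}\bar T_{ik}(x)\,\bar e(y)-\Pi\bar j(x)\cdot\Pi\bar j(y)}{|x-y|}\,dx\,dy+f(t),
\end{equation}
where $\int_{J'}|f|\,dt\lesssim E^2$ by \eqref{B3}.

Put $a:=\overline{U_t^2}$ and $b:=\Pi_{ik}\overline{\partial_iU\partial_kU}$. Then $\bar e=a-\bar\LL$ and $\Pi_{ik}\bar T_{ik}=b+(d-1)\bar\LL$. The projection $\Pi$ is unchanged when $x$ and $y$ are exchanged. We may therefore replace the numerator in \eqref{Mprime} by
\[
\Big[\frac{b(x)a(y)+b(y)a(x)}2-\Pi\bar j(x)\cdot\Pi\bar j(y)\Big]+\bar\LL(x)\big[(d-1)\bar e(y)-b(y)\big].
\]
The first bracket is nonnegative, because $|\Pi\bar j|^2\le ab$ by the Cauchy--Schwarz inequality. The second bracket is $O(\bar e(y))$. Since $e\ge|\nabla U|^2+U^2+\LL$, it is also bounded below by
\[
\overline{U^2}(y)+\bar\LL(y)\ge\overline{U^2}(y)-|\epsilon(y)| .
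\]
The numerator is thus at least
\[
w(x)\overline{U^2}(y)-C\,\bar e(x)|\epsilon(y)|-C\,|\epsilon(x)|\,\bar e(y).
\]
Integrating over $J'$ and using \eqref{err} and \eqref{pot}, we get
\begin{equation}\label{IM}
\int_{J'}\iint\frac{\overline{U^{p+1}}(t,x)\,\overline{U^2}(t,y)}{|x-y|}\,dx\,dy\,dt\lesssim E^2\big(1+|J|R^{-3}\big)\lesssim E^2 .
\end{equation}

\medskip\noindent\textbf{Third step: removing the averages.} The left-hand side of \eqref{IM} has the form
\[
\iint k(z,z')\,U^{p+1}(z)\,U^2(z')\,dz\,dz',\qquad k\ge0,
\]
where $z,z'$ are space-time points. If $z\in J''\times\R^d$ and $|z-z'|\le\frac12$, then $k(z,z')\gtrsim R^{-2}$: the time averages and the space averages each contribute a factor $R^{-1}$.

By \eqref{crude}, $|U(z')|\ge|U(z)|/2$ on the ball of radius $N^{-C}|U(z)|\le\frac12$ about $z$. Hence
\[
\int_{J''}\int|U|^{p+d+4}\,dx\,dt\le N^CR^2 .
\]
Using \eqref{crude} once more to raise the exponent to $Q$, we obtain Proposition \ref{Mor}. \qed

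\section{Proof of ``Polynomial Boundedness''}\label{S:poly}

\noindent\textbf{First step: sublinear growth.} By Proposition \ref{Str}, \eqref{Holder} and \eqref{crude}, there is a constant $\eta>0$ such that $\|u\|_{L^{q_c}(J)}\le\eta$ implies
\begin{equation}\label{loc}
\|u\|_{L^q(J)}+\|u\|_{L^{q_0}(J)}+\|\jD^{-1}\partial_tu\|_{L^{q_0}(J)}\lesssim E^{1/2}.
\end{equation}

Suppose that $\|U\|_{L^Q(J)}\le N^{-C_2}$, with $C_2$ large. We claim that $\|u\|_{L^{q_c}(J)}\le\eta$. Indeed, on any initial subinterval where this bound holds, we interpolate $U$ between $L^{q_0}$ and $L^Q$ and use \eqref{B2} for $P_{>N}u$. This improves the bound to $\eta/2$, and the claim follows by continuity.

By Proposition \ref{Mor}, any $J\subset[0,T]$ splits into at most $N^C(1+|J|)^{2/3}$ such intervals. Therefore
\begin{equation}\label{sub}
\|u\|_{L^{q_c}(J)}^{q_c}+\|u\|_{L^q(J)}^q\le N^C(1+|J|)^{2/3}.
\end{equation}
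Since $2<p<q_c$ and $\int u(t)^2dx\lesssim E$, H\"older's inequality also gives
\begin{equation}\label{subp}
\|u^p\|_{L^1(J)}\le N^C(1+|J|)^{1-c}.
\end{equation}

\medskip\noindent\textbf{Second step: the distant past.} Let $1\le T_0\le t_*\le T$ and
\[
\psi(t):=\int_0^{t_*-T_0}\frac{\sin((t-t')\jD)}{\jD}\,I(u^p)(t')\,dt'.
\]
The dispersive estimate for the Klein--Gordon equation bounds the $L^1\to L^\infty$ norm of the operator in the integrand by $N^C(t-t')^{-d/2}$. We sum over the dyadic values of $t-t'\ge T_0$. By \eqref{subp} and $d\ge2$, this gives $\|\psi\|_{L^\infty([t_*,T])}\le N^CT_0^{-c}$.

On the other hand, $\psi$ is the difference of the free evolutions of $\vec U(0)$ and $\vec U(t_*-T_0)$. So $\|\psi\|_{L^{q_0}}\lesssim E^{1/2}$. Since $q_0<q$,
\begin{equation}\label{past}
\|\psi\|_{L^q([t_*,T])}\le N^CT_0^{-c}.
\end{equation}

\medskip\noindent\textbf{Third step: a quiet window.} By \eqref{crude}, \eqref{B2} and $q\le q_c$, we can fix $\varepsilon=N^{-C}$ so small that
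\begin{equation}\label{small}
\|U\|_{L^q(J)}\le\varepsilon^{1/2}\quad\Longrightarrow\quad\|u\|_{L^{q_c}(J)}\le2N^{-\sigma/2}.
\end{equation}
Next fix $T_0=N^{C}$ so that the right-hand side of \eqref{past} is at most $\varepsilon$.

Let $U^{l}$ be the free evolution of $\vec U(0)$. By Proposition \ref{Str} and \eqref{B2}, we can split $[0,T]$ into at most $N^C$ intervals $J=[t_1,t_2]$ such that
\[
\|U^l\|_{L^q(J)}+\|P_{>N}u\|_{L^q(J)}\le\varepsilon .
\]
We show that $\|U\|_{L^q(J)}\le N^C$ on each of them.

Choose $T_1=N^C$ so large that $N^{C_3}T_0T_1^{-1/3}\le\varepsilon^q$, where $C_3$ is large compared with the exponent in \eqref{sub}. If $|J|\le T_1$, then \eqref{sub} suffices. Otherwise, \eqref{sub} and the pigeonhole principle give a window $[t_*-T_0,t_*]\subset[t_1,t_1+T_1]$ on which the $L^q$ norm of $U$ is at most $\varepsilon$.

For $t\in[t_*,t_2]$, split the Duhamel integral for $U$ at $t_*-T_0$ and at $t_*$. The first part is $\psi$. The second part is $O(\varepsilon)$ in $L^q$, by Proposition \ref{Str}, \eqref{Holder} and \eqref{small}. Thus $Z(t):=\|U\|_{L^q([t_*,t])}$ satisfies
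\[
Z(t)\lesssim\varepsilon+\|u\|_{L^{q_c}([t_*,t])}^{p-1}\big(Z(t)+\varepsilon\big).
\]
By \eqref{small} and continuity, $Z(t_2)\lesssim\varepsilon$. The remaining interval $[t_1,t_*]$ is covered by \eqref{sub}.

Summing over $J$ gives $\|U\|_{L^q}\le N^C$. By \eqref{crude} and \eqref{B2}, $\|u\|_{L^q}+\|u\|_{L^{q_c}}\le N^C$. So $[0,T]$ splits into $N^C$ intervals on which \eqref{loc} holds, and this gives the $L^{q_0}$ bounds. \qed

\section{Proof of ``Weighted Strichartz Estimates''}\label{S:weight}

\noindent\textbf{First step: the kernel.} Let $m\ge N^{1-\sigma/2}/2$. Let $k_m(t,x)$ be the convolution kernel of $P_m\jD^{-1}e^{\pm it\jD}$ or of $P_m^2\jD^{-1}e^{\pm it\jD}$. Then
\begin{equation}\label{ker}
|k_m(t,x)|\lesssim
\begin{cases}
m^{d-1}\langle mt\rangle^{-\frac{d-1}2}\,\big\langle m(|t|-|x|)\big\rangle^{-2},&|t|\le m,\\[1mm]
m^{\frac d2}|t|^{-\frac d2}\,\big\langle m^2(|t|-|x|)/|t|\big\rangle^{-2},&|t|\ge m .
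\end{cases}
\end{equation}
We recall the proof. If $m|t|\le1$ or $|x|\le|t|/2$, it is enough to integrate by parts in $\xi$. Otherwise put $|\xi|=m\rho$ and integrate over the sphere. This leaves a factor $O\big(m^{d-1}(m|t|)^{-(d-1)/2}\big)$ times integrals over $\rho\sim1$ with smooth amplitudes and phases
\[
m\rho\,(|t|\pm|x|)+\frac{|t|}m\,g(\rho),\qquad g(\rho):=m\big(\langle m\rho\rangle-m\rho\big).
\]
The derivatives of $g$ are bounded and $g''\sim1$, uniformly in $m$.

For $|t|\le m$ we absorb the second term of the phase into the amplitude and integrate by parts. For $|t|\ge m$, van der Corput's lemma gains $(m/|t|)^{1/2}$, and we integrate by parts when $m\big||t|\pm|x|\big|\gg|t|/m$. This proves \eqref{ker}.

\medskip\noindent\textbf{Second step: one frequency.} Let $\mathcal T$ be space-time convolution with $k_m$, $1_{t>0}k_m$ or $1_{t<0}k_m$. We claim that for admissible $V$,
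\begin{equation}\label{one}
\|V^{1/2}\mathcal TV^{1/2}\|_{L^2\to L^2}\lesssim(\lambda/m)^{1/r}\log m .
\end{equation}
Write $\mathcal T=\sum_\tau\mathcal T_\tau$ over dyadic $\tau\ge1/m$. Here $\mathcal T_\tau$ keeps the times $\tau/2<|t-t'|\le\tau$, except that $\mathcal T_{1/m}$ keeps $|t-t'|\le1/m$. For any $Y\ge0$, Schur's test gives
\[
\|Y^{1/2}\mathcal T_\tau Y^{1/2}\|_{L^2\to L^2}\lesssim\sup_z\int\kappa_\tau(z-z')\,Y(z')\,dz',
\]
where $\kappa_\tau$ is the right-hand side of \eqref{ker} restricted to these times. The level sets of $|t-t'|-|x-x'|$ consist of pieces of light cones. Integrating first over them, we obtain
\begin{equation}\label{Schur}
\|Y^{1/2}\mathcal T_\tau Y^{1/2}\|_{L^2\to L^2}\lesssim\frac{\|Y\|_\MM}m\times
\begin{cases}
(m/\tau)^{\frac{d-1}2},&\tau\le m,\\
(m/\tau)^{\frac{d-2}2},&\tau>m .
\end{cases}
\end{equation}
There are three cases.

\begin{itemize}
\item \textbf{Case 1}: $\tau\le m$. Plancherel's theorem gives $\|\mathcal T_\tau\|_{L^2\to L^2}\lesssim\tau/m$. We interpolate this with \eqref{Schur} for $Y=V^r$, using the analytic family $V^{\zeta r/2}\mathcal T_\tau V^{\zeta r/2}$ at $\zeta=1/r$. Since $\frac{d-1}{2r}=1-\frac1r$, the powers of $\tau/m$ cancel and the bound is $(\lambda/m)^{1/r}$.

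\item \textbf{Case 2}: $m<\tau\le\tau_1:=m^5N^{2C_1}$. The estimate \eqref{Schur} with $Y=V$ gives the bound $\lambda/m\le(\lambda/m)^{1/r}$.

\item \textbf{Case 3}: $\tau>\tau_1$. We use Schur's test with $\kappa_\tau\lesssim(m/\tau)^{d/2}$ and the last condition in \eqref{adm}. This gives $m^{3/2}N^{C_1}\tau^{-1/2}$, and the sum over $\tau>\tau_1$ is $O(1/m)$.
\end{itemize}
Cases 1 and 2 contain $O(\log m)$ values of $\tau$, so \eqref{one} follows.

\medskip\noindent\textbf{Third step: summation.} By \eqref{lam} and $r\le2$,
\[
\sum_{m\ge\mu/2}\big((\lambda/m)^{1/r}\log m\big)^{1/2}\lesssim\big(N^{-\sigma/4}\log N\big)^{1/2}\lesssim\beta^{1/2}.
\]
If $V,V'$ are admissible, so is $(V+V')/2$. Hence \eqref{one} gives
\[
\Big\|V'^{1/2}\int_0^tP_{>\mu}\jD^{-1}e^{\pm i(t-t')\jD}V^{1/2}F_2\,dt'\Big\|_{L^2}\lesssim\beta\|F_2\|_{L^2}.
\]
By the $TT^*$ argument it also gives
\begin{equation}\label{hom}
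\|V^{1/2}P_{>\mu/2}\,e^{\pm it\jD}f\|_{L^2}\lesssim\beta^{1/2}\|f\|_{H^{1/2}} .
\end{equation}
The dual of \eqref{hom} bounds the contribution of $F_2$ in $L^\infty_tH^{1/2}$.

It remains to estimate the contribution of $F_2$ in $L^q$ and that of $F_1$ in the weighted norm. We compose \eqref{hom}, or its dual, with the homogeneous Strichartz estimate, or its dual. We then apply the Christ--Kiselev lemma, which is allowed because $q'<2<q$. Together with Proposition \ref{Str}, this proves Proposition \ref{W}. \qed

\section{Proof of ``Global Control of the High Frequencies''}\label{S:high}

We first check that the flux of the mollified energy produces admissible weights.

\begin{lem}\label{Lem}
Assume \eqref{B1}--\eqref{B3} and let $B:=|U|+N^{-1}|\partial U|$. Then
\[
\|B^{p+1}\|_\MM\lesssim E,\qquad \|B^{q_c}\|_\MM\lesssim\lambda .
\]
If $C_1$ is large enough, then $cB^{p-1}$ is admissible.
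\end{lem}

\begin{proof}
By \eqref{B1}, $\int(U_\gamma^2+U_\gamma^{p+1}+|\nabla U_\gamma|^2)\,dx\lesssim E$. If $d=3$, then $q_c=p+1$ and $\lambda=E$. If $d=2$, the Gagliardo--Nirenberg inequality gives
\[
\int|U_\gamma|^{q_c}\lesssim\Big(\int U_\gamma^{p+1}\Big)\Big(\int|\nabla U_\gamma|^2\Big)^{\frac{p-5}4}\lesssim E^{\frac{p-1}4}=\lambda .
\]
The function $N^{-1}\nabla U$ is the convolution of $U$ with a kernel bounded in $L^1$. So it obeys the same bounds on cones.

On a cone, $|(\partial_tU)_\gamma|\le|\nabla U_\gamma|+|(\nabla U)_\gamma|$. By \eqref{crude}, for $a\ge2$,
\[
\int|N^{-1}\nabla U_\gamma|^a\,dx\lesssim N^{-2}E\,(N^{d-2}E)^{\frac{a-2}2}.
\]
By \eqref{lam}, the right-hand side is at most $E$ for $a=2$ and $a=p+1$, and at most $\lambda$ for $a=q_c$. This proves the two stated bounds, and also $\|B^2\|_\MM\lesssim E$. Interpolation gives $\|B^{p-1}\|_\MM\lesssim E\le\lambda$.

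It remains to check the last condition in \eqref{adm}. For $d=3$ it follows from $\int B^2dx\lesssim E$. For $d=2$ we have $p-1\ge4=q_0$, and it follows from Proposition \ref{Poly} and \eqref{crude}.
\end{proof}

Let $a(\mu):=\|P_{>\mu}u\|_X$ and $\mu_0:=N^{1-\sigma/2}$. Proposition \ref{W} with $F_1=-u^p$, together with \eqref{Holder} and Proposition \ref{Poly}, gives the rough bound
\begin{equation}\label{base}
a(\mu)\le N^C,\qquad\mu\ge\mu_0 .
\end{equation}

Now let $\mu\ge K\mu_0$ and $\ell:=P_{\le\mu/K}u$. The spectrum of $\ell^p$ lies in $|\xi|\le\mu$. Hence
\[
P_{>\mu}(u^p)=P_{>\mu}\big(\Theta\,P_{>\mu/K}u\big),\qquad|\Theta|\lesssim|u|^{p-1}+|\ell|^{p-1}.
\]
Write $u=U+P_{>N}u$, both in $u$ and in $\ell$. By Lemma \ref{Lem} and \eqref{B2}, we can split $\Theta=\Theta_1+\Theta_2$ so that $\|\Theta_1\|_{L^r}\lesssim N^{-\sigma/2}$ and $|\Theta_2|\lesssim V$ for an admissible $V$. Proposition \ref{W} then yields
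\[
a(\mu)\le C\delta(\mu)+C\big(N^{-\sigma/2}+\beta\big)\,a(\mu/K)\le C\delta(\mu)+\vartheta\,a(\mu/K),\qquad\vartheta:=N^{-\sigma/10}.
\]

Let $\mu\ge N/K^2$. We iterate this inequality $n:=\lfloor\log_K(\mu/\mu_0)\rfloor$ times and end with \eqref{base}:
\[
a(\mu)\lesssim\sum_{0\le j<n}\vartheta^j\delta(\mu/K^j)+\vartheta^nN^C .
\]
We have $\vartheta\le K^{-2}$ and $n\ge c\log N$. So
\[
\vartheta^nN^C\le K^{-n}N^{C-c\log N}\le\mu^{-1}
\]
for large $N$. With \eqref{env}, this proves \eqref{high1}.

Finally, Bernstein's inequality gives $\|P_mu\|_{L^\infty}\lesssim m^{\frac{d-1}2}a(m/4)$. Interpolating with $L^q$, we get
\[
\|P_mu\|_{L^{q_c}}\lesssim m^{s_c-\frac12}a(m/4)\lesssim Am^{-\sigma},\qquad m\ge2N/K .
\]
Summation over $m$ gives \eqref{high2}. \qed

\section{Proof of ``Almost Conservation Law''}\label{S:AC}

Let $\ell:=P_{\le N/K}u$ and $h:=u-\ell$, so that $U=\ell+Ih$. Put $\alpha:=AN^{\frac12-s}$. By Proposition \ref{High} and \eqref{lam},
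\begin{equation}\label{hb}
\|h\|_X\lesssim\alpha,\qquad\|h\|_{L^{q_c}}\lesssim1,\qquad N\alpha^2\le N^{-\sigma/2}E .
\end{equation}
The function $Ih$ obeys the same bounds as $h$.

Since $I(\ell^p)=\ell^p$, expansion in $h$ gives $\RR=p\,\mathcal C+\RR_2$, where
\begin{gather*}
\mathcal C:=\ell^{p-1}Ih-I(\ell^{p-1}h),\\
|\RR_2|\lesssim|Ih|^2(|\ell|+|Ih|)^{p-2}+|\phi_N|*\big(h^2(|\ell|+|h|)^{p-2}\big),
\end{gather*}
and $\phi_N$ is the kernel of $I$. The spectrum of $\ell^{p-1}$ lies in $|\xi|\le N/50$. So only the frequencies $0.9N\le|\xi|\le2.1N$ of $h$ contribute to the commutator $\mathcal C$. In particular we may replace $h$ in $\mathcal C$ by $h_1:=P_{\le4N}h$, and the spectrum of $\mathcal C$ lies in $0.8N\le|\xi|\le2.2N$.

Let $\mathcal D$ be the identity or one of the derivatives $\partial_t,\partial_i$. Write
\[
\mathcal DU\cdot\RR=H+L,\qquad H:=p\,\mathcal D\ell\cdot\mathcal C,\qquad L:=p\,\mathcal DIh\cdot\mathcal C+\mathcal DU\cdot\RR_2 .
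\]
Below, $\tilde B$ denotes a finite sum of averages of spatial translates of the function $B$ of Lemma \ref{Lem}. It satisfies the conclusions of that lemma. We have $|\ell|+N^{-1}|\mathcal D\ell|+N^{-1}|\mathcal DU|\lesssim\tilde B$.

\begin{itemize}
\item \textbf{The term $L$.} It contains two high-frequency factors. Move the convolutions with $|\phi_N|$ onto $\mathcal DIh$ and $\mathcal DU$, and apply Young's inequality to the remaining factors. Then $\|L\|_{L^1}$ is bounded by a finite sum of averages of terms of the form
\[
CN\iint\big(\tilde B^{p-1}+|g|^{p-1}\big)\,|f_1||f_2|\,dx\,dt .
\]
Here $g$ is $h$ or $Ih$, and $f_1,f_2$ are translates of $h$, $Ih$ or $N^{-1}\mathcal DIh$, so that $|f_i|_X\lesssim\alpha$. We use the weighted part of the norm for $\tilde B^{p-1}$, and H\"older's inequality with $\frac1r+\frac2q=1$ for $|g|^{p-1}$. By \eqref{hb},
\begin{equation}\label{Lb}
\|L\|_{L^1}\lesssim N\alpha^2\le N^{-\sigma/2}E .
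\end{equation}

\item \textbf{The term $H$.} Its spectrum lies in $N/2\le|\xi|\le3N$. So $P_{\le1}H=0$, and \eqref{Lb} already gives the required bounds for $P_{\le1}(\mathcal DU\,\RR)$.

Moreover $H=\operatorname{div}(\Phi*H)$ for a vector-valued kernel $\Phi$ with $\|\Phi\|_{L^1}\lesssim N^{-1}$. For $\gamma\in\Gamma$ and $0<t<T$, the set $\{x:\gamma(x)>t\}$ is empty, all of $\R^d$, a ball, or the exterior of a ball, up to a null set. The divergence theorem in $x$ therefore gives
\[
\Big|\iint_{0<t<\gamma(x)}H\,dx\,dt\Big|\lesssim N^{-1}\|H\|_\MM .
\]

A function $f$ on $\R^d$ with spectrum in $|\xi|\lesssim N$ satisfies $\int_\Sigma|f|^q\lesssim N\int_{\R^d}|f|^q$ on every sphere $\Sigma$. Indeed $|f|^q$ is dominated by its convolution with a rapidly decreasing bump at scale $1/N$. Slicing a cone by time, we get $\||h_1|^q\|_\MM\lesssim N\alpha^q$.

By translation invariance, $N^{-1}\|H\|_\MM$ is bounded by averages of terms $\|\tilde B^pf\|_\MM$, where $f$ is a translate of $h_1$ or $Ih_1$. H\"older's inequality and Lemma \ref{Lem} give
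\begin{align*}
\|\tilde B^pf\|_\MM&\le\|\tilde B^{p+1}\|_\MM^{\frac12}\,\|\tilde B^{q_c}\|_\MM^{\frac1{2r}}\,\||f|^q\|_\MM^{\frac1q}\\
&\lesssim E^{\frac12}\,(\lambda/N)^{\frac1{2r}}\,(N\alpha^2)^{\frac12}\le N^{-\sigma/4}E .
\end{align*}
\end{itemize}

Taking $\mathcal D=\partial_t$ and inserting the bounds for $L$ and $H$ into \eqref{flux}, we obtain $|E_\gamma(U)-E_0(U)|\lesssim N^{-\sigma/4}E$ for all $\gamma\in\Gamma$. This proves Proposition \ref{AC} and completes the proof of Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{Br} P. Brenner, \emph{On space-time means and everywhere defined scattering operators for nonlinear Klein--Gordon equations}, Math. Z. 186 (1984).

\bibitem{CIW} A. Carbery, M. Iliopoulou and H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, arXiv:2302.11877.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).

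\bibitem{CKSTT1} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation}, Math. Res. Lett. 9 (2002).

\bibitem{CKSTT2} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004).

\bibitem{D1} B. Dodson, \emph{Global well-posedness for the defocusing, cubic, nonlinear wave equation in three dimensions for radial initial data in $\dot H^s\times\dot H^{s-1}$, $s>\frac12$}, arXiv:1506.06239.

\bibitem{D2} B. Dodson, \emph{Global well-posedness and scattering for the radial, defocusing, cubic nonlinear wave equation}, arXiv:1809.08284.

\bibitem{GV} J. Ginibre and G. Velo, \emph{Time decay of finite energy solutions of the non linear Klein--Gordon and Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 43 (1985).

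\bibitem{NLS2} \emph{Global well-posedness and scattering for defocusing nonlinear Schr\"odinger equations on $\R^2$ at almost critical regularity}, arXiv:2612.17276.

\bibitem{KPV} C. Kenig, G. Ponce and L. Vega, \emph{Global well-posedness for semi-linear wave equations}, Comm. Partial Differential Equations 25 (2000).

\bibitem{KR} S. Kwon and T. Roy, \emph{Scattering of rough solutions of the nonlinear Klein--Gordon equations in 3D}, Adv. Differential Equations 21 (2016).

\bibitem{LS} H. Lindblad and C. Sogge, \emph{On existence and scattering with minimal regularity for semilinear wave equations}, J. Funct. Anal. 130 (1995).

\bibitem{MS} C. Morawetz and W. Strauss, \emph{Decay and scattering of solutions of a nonlinear relativistic wave equation}, Comm. Pure Appl. Math. 25 (1972).

\bibitem{Na} K. Nakanishi, \emph{Energy scattering for nonlinear Klein--Gordon and Schr\"odinger equations in spatial dimensions 1 and 2}, J. Funct. Anal. 169 (1999).

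\bibitem{R1} T. Roy, \emph{Adapted linear-nonlinear decomposition and global well-posedness for solutions to the defocusing cubic wave equation on $\R^3$}, Discrete Contin. Dyn. Syst. 24 (2009); arXiv:0710.1115.

\bibitem{R2} T. Roy, \emph{Introduction to scattering for radial 3D NLKG below energy norm}, J. Differential Equations 248 (2010).

\bibitem{RV} A. Ruiz and L. Vega, \emph{Local regularity of solutions to wave equations with time-dependent potentials}, Duke Math. J. 76 (1994).

\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem{St} R. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. 44 (1977).

\bibitem{SZ} Q. Su and Z. Zhao, \emph{Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$}, arXiv:2609.24830.

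\end{thebibliography}

\end{document}
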